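\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\usepackage{microtype}
\usepackage{hyperref}

\newcommand*{\Cst}{\textup C^*}
\newcommand*{\nb}{\nobreakdash}
\newcommand*{\Star}{\(^*\)\nobreakdash-}
\newcommand*{\Mult}{\mathcal M}
\newcommand*{\Mloc}{\mathcal M_{\mathrm{loc}}}
\newcommand*{\Hils}{\mathfrak H}
\newcommand*{\Bound}{\mathbb B}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\braket}[2]{\langle#1\,{\mid}\,#2\rangle}
\newcommand*{\id}{\mathrm{id}}
\newcommand*{\ima}{\mathrm i}
\newcommand*{\eul}{\mathrm e}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\N}{\mathbb N}
\newcommand*{\R}{\mathbb R}
\newcommand*{\CC}{\mathbb C}
\newcommand*{\TT}{\mathbb T}
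\newcommand*{\Alg}{\mathcal A}
\newcommand*{\la}{\mathsf a}
\newcommand*{\lb}{\mathsf b}
\newcommand*{\lc}{\mathsf c}
\newcommand*{\bs}{\backslash}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\clsp}{\overline{span}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Derivations, local multipliers and proper outerness]%
{Derivations, local multipliers and proper outerness:
  counterexamples from Morita coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

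\keywords{derivation; local multiplier algebra; properly outer;
  Kishimoto's condition; Morita equivalence; Fell bundle; AF-algebra}
\subjclass[2020]{Primary 46L57; Secondary 46L05, 46L40, 46L55}

\begin{document}

\begin{abstract}
  We show that a derivation of a \(\Cst\)\nb-algebra need not be
  implemented by a local multiplier.  So Pedersen's theorem of 1978
  fails without separability.  We build, in ZFC, a unital, primitive
  AF-algebra~\(A\) of density~\(\aleph_1\) with a derivation that is
  inner neither in the local multiplier algebra of~\(A\) nor in any of
  its transfinite iterates.  Hence some \(\Cst\)\nb-algebra equals its
  own local multiplier algebra and still has an outer derivation.  For
  each countable ordinal~\(\gamma\), another derivation of~\(A\) first
  becomes inner after \(\gamma+1\) iterations.  Thus the iterated
  local multiplier algebras of~\(A\) increase strictly through all
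  countable ordinals; in particular, the third differs from the
  second.  The same example shows that Elliott's proper outerness is
  not Morita invariant and does not imply Kishimoto's condition.  Its
  Morita globalisation carries a minimal, pointwise properly outer
  action of an amenable group whose crossed product is not simple.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Between 1966 and 1978, it became clear that derivations of
\(\Cst\)\nb-algebras are close to being inner.  Sakai~\cite{Sakai}
showed that a derivation of a simple \(\Cst\)\nb-algebra is
implemented by a multiplier.  For algebras with many ideals,
Elliott~\cite{Elliott:Multipliers} and Pedersen~\cite{Pedersen}
replaced the multiplier algebra by the inductive limit of the
multiplier algebras of all essential ideals.  This is now called the
\emph{local multiplier algebra} \(\Mloc(A)\).  Pedersen proved that
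each derivation of a \emph{separable} \(\Cst\)\nb-algebra~\(A\) is
inner in~\(\Mloc(A)\).  The theory that grew out of this result is the
subject of the monograph by Ara and Mathieu~\cite{Ara-Mathieu:Book}.

The purpose of this article is to decide whether Pedersen's theorem
holds for all \(\Cst\)\nb-algebras.  This is one of the basic problems
about local multipliers, see \cite{Ara-Mathieu:Book, Gogic}, and to
our knowledge it has remained open.  Separability is not needed for
simple algebras by Sakai's theorem, nor for subhomogeneous algebras by
a result of Gogi\'c~\cite{Gogic}.  Hamana, Okayasu and
Sait\^o~\cite{HOS} showed that any derivation is inner in the
injective envelope, which contains \(\Mloc(A)\) by the work of Frank
and Paulsen~\cite{Frank-Paulsen}.

A second problem concerns the chain
\[
  A\subseteq \Mloc(A)\subseteq \Mloc(\Mloc(A))\subseteq \dotsb.
\]
We denote its terms by~\(A^{(\gamma)}\) and continue it through the
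ordinals.  Pedersen asked whether \(A^{(2)}=A^{(1)}\).
Somerset~\cite{Somerset} proved this for a large class of separable
algebras.  Ara and Mathieu~\cite{Ara-Mathieu:Not_simple} found the
first counterexample, and further ones appear in \cite{AFM,
  Ara-Mathieu:Second}.  This left the question whether the chain
always stops at the second term, or at least after finitely many
terms.  We know of no earlier example with \(A^{(3)}\neq A^{(2)}\).

A third problem comes from crossed products.
Elliott~\cite{Elliott:Simple} defined \emph{proper outerness} of an
automorphism through its distance from inner automorphisms of ideals.
Olesen and Pedersen~\cite{Olesen-Pedersen} showed that, on a separable
algebra, this is equivalent to the condition used by
Kishimoto~\cite{Kishimoto}.  So minimal, pointwise properly outer
actions on separable algebras have simple reduced crossed products.
Kishimoto's condition always implies proper outerness, but the known
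proof of the converse needs separability, compare
\cite[Example~2.2]{KM:Extension}.

One \(\Cst\)\nb-algebra~\(A\) settles all three problems in the
negative.  It is unital, primitive and approximately
finite-dimensional.  Its density character is~\(\aleph_1\), the least
value that Pedersen's theorem allows.  It has a derivation~\(\delta\)
that is not inner in~\(A^{(\gamma)}\) for any ordinal~\(\gamma\).
Even more, no element of~\(A^{(\gamma)}\) gives a better approximation
to~\(\delta\) than~\(0\) does (Theorem~\ref{the:never_inner}).  Hence
there is a \(\Cst\)\nb-algebra~\(D\) with \(\Mloc(D)=D\) that has an
outer derivation (Corollary~\ref{cor:closed_outer}).  For each
countable~\(\gamma\), some derivation of~\(A\) is inner
in~\(A^{(\gamma+1)}\) and not in~\(A^{(\gamma)}\), so that
\(A^{(\gamma)}\neq A^{(\gamma+1)}\) (Theorem~\ref{the:tower}).  The
flow \(\exp(\ima t\delta)\) is properly outer for
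\(\abs{t}\ge\pi/2\) and never satisfies Kishimoto's condition
(Theorem~\ref{the:properly_outer}).  Finally, the simplicity theorem
of Elliott, Olesen and Pedersen fails for an action of the
Baumslag--Solitar group \(\Z[1/2]\rtimes\Z\) on a non-separable
AF-algebra (Theorem~\ref{the:not_simple}).  We use no axioms beyond
ZFC.  We make no claim about the length of the above chain for
separable algebras.

Our method starts from two ideas in the work of Kwa\'sniewski and
Meyer~\cite{KM}.  They show that Kishimoto's condition and several
related properties may be tested on a \emph{Morita covering}, that is,
on pieces that are Morita equivalent to ideals.  And they turn Fell
bundles into group actions by the \emph{Morita globalisation} of
Abadie~\cite{Abadie} and Quigg~\cite{Quigg}.  They also remark that
proper outerness does not seem to fit into this framework.  We turn
this mismatch into a construction.  Our algebra~\(A\) is the unit
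fibre of a Fell bundle over~\(\Z\).  Its largest proper ideal is
covered by corners that are isomorphic to~\(A\), and~\(\delta\)
becomes~\(\delta/2\) on each of them.  So~\(\delta\) is arbitrarily
small on the pieces of a Morita covering.  To approximate it by a
multiplier, however, one has to glue over these pieces.  We let
uncountably many corners overlap in such a way that the gluing is
impossible.  The obstruction reproduces itself in each corner, and
therefore survives all iterations of~\(\Mloc\).  The Morita
globalisation then makes the self-similarity part of a minimal group
action.

Two more ingredients are borrowed.  Without overlaps, our construction
is a variant of Elliott's example of a derivation of the core
of~\(\mathcal O_\infty\), which is recorded in
\cite[Example~2.14]{KM}.  The obstruction to gluing is the one behind
the non-normal ``planks'' and ``corkscrews'' of general topology,
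see~\cite{Steen-Seebach}.  Non-normality has been used before to make
multiplier algebras small, notably by Ghasemi and
Koszmider~\cite{Ghasemi-Koszmider}.  Their algebra contains the
compact operators as an essential ideal, so that its local multiplier
algebra is a Type~I factor.  The difficulty here is to have the
obstruction in \emph{every} non-zero ideal.

Section~\ref{sec:local} recalls the classical results and proves some
elementary facts about local multipliers of irreducible algebras.
Section~\ref{sec:isometries} associates a Fell bundle to a family of
isometries with overlapping ranges.  Section~\ref{sec:relations}
chooses the overlaps and defines the derivations.
Section~\ref{sec:limits} contains the obstruction to gluing.  The
theorems on derivations follow in Section~\ref{sec:main}, and those on
automorphisms and crossed products in Section~\ref{sec:outer}.

\section{Local multipliers and proper outerness}
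\label{sec:local}

Ideals are closed and two-sided.  We call a \(\Cst\)\nb-algebra an
\emph{AF-algebra} if it is the closure of a directed union of
finite-dimensional \Star{}subalgebras.  A \(\Cst\)\nb-subalgebra
\(C\subseteq D\) \emph{detects ideals} in~\(D\) if \(J\cap C\neq0\)
for each non-zero ideal~\(J\) in~\(D\).

If \(J'\subseteq J\) are essential ideals in a
\(\Cst\)\nb-algebra~\(C\), then restriction embeds the multiplier
algebra \(\Mult(J)\) into \(\Mult(J')\).  The inductive limit of this
system is \(\Mloc(C)\).  We put
\[
  C^{(0)}\defeq C,\qquad
  C^{(\gamma+1)}\defeq \Mloc(C^{(\gamma)}),\qquad
  C^{(\gamma)}\defeq \varinjlim_{\eta<\gamma} C^{(\eta)}
  \quad\text{for limit ordinals }\gamma.
\]
We write \(\ad(m)\) for the map \(c\mapsto [m,c]=mc-cm\).  A
derivation of~\(C\) is \emph{inner in} \(D\supseteq C\) if it is equal
to \(\ad(m)|_C\) for some \(m\in D\).

\begin{theorem}[\cite{Pedersen}]
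  \label{the:Pedersen}
  Each derivation of a separable \(\Cst\)\nb-algebra~\(C\) is inner
  in \(\Mloc(C)\).
\end{theorem}

Now let \(C\subseteq\Bound(\Hils)\) act irreducibly on a Hilbert
space~\(\Hils\).  Any non-zero ideal~\(J\) in~\(C\) acts irreducibly
as well.  So~\(J\) is essential, and we may identify
\[
  \Mult(J)=\{m\in\Bound(\Hils)\mid mJ\subseteq J,\ Jm\subseteq J\}.
\]
The restriction maps become inclusions.  Thus \(\Mloc(C)\) is the norm
closure of the directed union of these algebras.  It is again
irreducible.  So we may and will view all~\(C^{(\gamma)}\) as
\(\Cst\)\nb-subalgebras of~\(\Bound(\Hils)\).  The next lemma is
standard for \(\gamma=1\), compare~\cite{Ara-Mathieu:Book}.

\begin{lemma}
  \label{lem:tower}
  Let \(C\subseteq\Bound(\Hils)\) be irreducible and let~\(\gamma\) be
  an ordinal.
  \begin{enumerate}
  \item \label{en:tower_detect}%
    \(C\) detects ideals in~\(C^{(\gamma)}\).
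  \item \label{en:tower_derivation}%
    If \(h\in\Bound(\Hils)\) and \([h,C]\subseteq C\), then
    \([h,C^{(\gamma)}]\subseteq C^{(\gamma)}\).
  \item \label{en:tower_corner}%
    If \(e\in C\) is a non-zero projection, then
    \((eCe)^{(\gamma)}=eC^{(\gamma)}e\) in \(\Bound(e\Hils)\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  We use transfinite induction.  A non-zero ideal in the closure of a
  directed union of \(\Cst\)\nb-algebras meets one of them
  non-trivially.  This gives the limit step
  for~\ref{en:tower_detect}.  The other limit steps follow by
  continuity.  So it suffices to treat \(\gamma=1\).  Let~\(J\) be a
  non-zero ideal in~\(C\).

  Since~\(J\) is essential in \(\Mult(J)\), any non-zero ideal in
  \(\Mult(J)\) meets~\(C\) non-trivially.  This
  proves~\ref{en:tower_detect}.  In the situation
  of~\ref{en:tower_derivation}, the Leibniz rule and \(J=J\cdot J\)
  give \([h,J]\subseteq J\).  If \(m\in\Mult(J)\) and \(y\in J\), then
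  \([h,m]y=[h,my]-m[h,y]\in J\), and similarly \(y[h,m]\in J\).  Hence
  \([h,\Mult(J)]\subseteq\Mult(J)\).

  The non-zero ideals in~\(eCe\) are exactly the corners~\(eJe\).
  So~\ref{en:tower_corner} follows if \(\Mult(eJe)=e\Mult(J)e\).  The
  inclusion~\(\supseteq\) is clear.  Let \(m\in\Mult(eJe)\), extended
  by~\(0\) to~\(\Hils\).  If \(y\in eJ\), then \(yy^*\in eJe\), and so
  \(my=\lim m(yy^*)^{1/n}y\in J\).  Thus \(mJ=meJ\subseteq J\).  The
  same applies to~\(m^*\), so that \(m\in\Mult(J)\).
\end{proof}

\begin{lemma}
  \label{lem:one_corner}
  Let \(C\subseteq\Bound(\Hils)\) be unital and irreducible and let
  \(h=h^*\in\Bound(\Hils)\) satisfy \([h,C]\subseteq C\).
  \begin{enumerate}
  \item \label{en:inner_iff}%
    \(\ad(h)|_C\) is inner in~\(C^{(\gamma)}\) if and only if
    \(h\in C^{(\gamma)}\).
  \item \label{en:one_corner}%
    If \(he\in C^{(\gamma)}\) for some non-zero projection \(e\in C\),
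    then \(h\in C^{(\gamma+1)}\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  If \(\ad(h)|_C=\ad(m)|_C\), then \(h-m\) is a scalar.  This
  gives~\ref{en:inner_iff}.  For~\ref{en:one_corner}, let~\(J\) be the
  ideal in~\(C^{(\gamma)}\) generated by~\(e\).  If
  \(c,d\in C^{(\gamma)}\), then
  \[
    hced=[h,c]ed+c(he)ed\in J
  \]
  by Lemma~\ref{lem:tower}.\ref{en:tower_derivation}.  So
  \(hJ\subseteq J\), and \(h\in\Mult(J)\) because \(h=h^*\).
\end{proof}

\begin{definition}[\cite{Elliott:Simple, Kishimoto}]
  \label{def:outer}
  An automorphism~\(\alpha\) of a \(\Cst\)\nb-algebra~\(C\) is
  \emph{properly outer} if \(\norm{\alpha|_J-\Ad(u)}=2\)
  whenever~\(J\) is a non-zero ideal with \(\alpha(J)=J\) and
  \(u\in\Mult(J)\) is unitary.  It satisfies \emph{Kishimoto's
    condition} if
  \[
    \inf{}\{\norm{ab\alpha(a)}\mid a\in D^+,\ \norm{a}=1\}=0
  \]
  for all \(b\in C\) and all non-zero hereditary subalgebras
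  \(D\subseteq C\).  A group action is \emph{pointwise properly outer}
  if each non-trivial group element acts by a properly outer
  automorphism.  It is \emph{minimal} if it leaves no ideal besides
  \(0\) and~\(C\) invariant.
\end{definition}

\begin{theorem}[{\cite{Olesen-Pedersen}, see also \cite[Section~2]{KM}}]
  \label{the:OP}
  Let~\(C\) be separable.  An automorphism of~\(C\) is properly outer
  if and only if it satisfies Kishimoto's condition.  If a discrete
  group acts on~\(C\) in a pointwise properly outer way, then~\(C\)
  detects ideals in the reduced crossed product.  If the action is
  also minimal, the reduced crossed product is simple.
\end{theorem}

We quote Theorems \ref{the:Pedersen} and~\ref{the:OP} only for
comparison.  To verify proper outerness, we shall use the closed
numerical range
\[
  \Num(y)\defeq\{\varphi(y)\mid \varphi\text{ is a state on }
  \Bound(\Hils)\}
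\]
of \(y\in\Bound(\Hils)\).  This set is compact and convex.  By the
Toeplitz--Hausdorff Theorem, it is the closure of
\(\{\braket{\xi}{y\xi}\mid \norm{\xi}=1\}\).

\begin{lemma}
  \label{lem:numerical}
  Let \(C\subseteq\Bound(\Hils)\) be irreducible and let~\(v\) be a
  unitary with \(vCv^*=C\).  Assume \(0\in\Num(mv)\) whenever
  \(m\in\Mult(J)\) for a non-zero ideal~\(J\) with \(vJv^*=J\).  Then
  \(\Ad(v)|_C\) is properly outer.
\end{lemma}

\begin{proof}
  Let~\(J\) be as above and let \(u\in\Mult(J)\) be unitary.  There
  are unit vectors~\(\xi_n\) with
  \(t_n\defeq\braket{\xi_n}{u^*v\xi_n}\to0\).  Let~\(y_n\) be the
  operator that is~\(1\) on~\(\CC\xi_n\) and~\(-1\) on its orthogonal
  complement.  The vector state of~\(v\xi_n\) takes the value
  \(2-2\abs{t_n}^2\) on \(vy_nv^*-uy_nu^*\).  So \(\Ad(v)-\Ad(u)\) has
  norm~\(2\) on~\(\Bound(\Hils)\).  It has the same norm on~\(J\) by
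  the Kaplansky Density Theorem.
\end{proof}

\section{Overlapping isometries and their Fell bundles}
\label{sec:isometries}

We are going to build isometries whose ranges meet in a prescribed
pattern.  The monoids below have complemented presentations in the
sense of Dehornoy~\cite{Dehornoy}, and the isometries satisfy
relations of the kind studied by Nica~\cite{Nica}.  We prove what we
need directly.

\begin{definition}
  \label{def:overlap}
  An \emph{overlap system} consists of a set~\(\Lambda\) of
  \emph{letters}, an infinite subset \(\Lambda_0\subseteq\Lambda\), a
  symmetric, irreflexive relation~\(\sim\) on~\(\Lambda\), and a letter
  \(x\bs y\in\Lambda_0\) for each ordered pair \(x\sim y\), such that
  \begin{enumerate}[wide,label=\textup{(\ref*{def:overlap}.\arabic*)}]
  \item \label{en:independent}%
    there are no \(u,v\in\Lambda_0\) with \(u\sim v\);
  \item \label{en:injective}%
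    for each \(x\in\Lambda\), the map \(y\mapsto x\bs y\) is injective.
  \end{enumerate}
  Its \emph{monoid}~\(P\) has the generators~\(\Lambda\) and the
  relations
  \[
    x\,(x\bs y)=y\,(y\bs x)\qquad\text{for }x\sim y.
  \]
\end{definition}

We fix an overlap system for the rest of this section.  The relations
preserve the length of words.  So each \(p\in P\) has a
length~\(\abs{p}\).

\begin{lemma}
  \label{lem:cancel}
  Let \(x,y\in\Lambda\) and \(p,q\in P\).  Then \(xp=yq\) if and only
  if either \((x,p)=(y,q)\), or \(x\sim y\) and there is \(r\in P\)
  with \(p=(x\bs y)r\) and \(q=(y\bs x)r\).
\end{lemma}

\begin{proof}
  Write \((x,p)\equiv(y,q)\) if one of the two alternatives holds.
  This clearly implies \(xp=yq\).  We prove the converse by induction
  on \(n=\abs{p}=\abs{q}\).  The case \(n=0\) is trivial.  Let
  \(n\ge1\).  The relation~\(\equiv\) is reflexive and symmetric.
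  Suppose \((x,p)\equiv(y,q)\equiv(x',p')\), both times by the second
  alternative, with elements \(r\) and~\(r'\).  Then
  \((y\bs x)r=q=(y\bs x')r'\).  The induction hypothesis
  and~\ref{en:independent} give \(y\bs x=y\bs x'\) and \(r=r'\).  Then
  \(x=x'\) by~\ref{en:injective}, and \(p=p'\).  So~\(\equiv\) is an
  equivalence relation on the pairs \((x,p)\) with \(\abs{p}=n\).

  Assign to a word of length \(n+1\) the pair formed by its first
  letter and the class in~\(P\) of the remaining word.  Applying a
  defining relation to the first two letters gives an equivalent pair.
  Applying it elsewhere does not change the pair.  Thus \(xp=yq\)
  implies \((x,p)\equiv(y,q)\).
\end{proof}

Fix a letter \(z\in\Lambda_0\).  Identify \(p,q\in P\) if
\(pz^k=qz^l\) for some \(k,l\ge0\).  Let~\(S\) be the quotient set and
\(o\in S\) the class of the empty word.  The monoid~\(P\) acts
on~\(S\) on the left, with \(S=Po\) and \(zo=o\).
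Lemma~\ref{lem:cancel} remains true for \(p,q,r\) in~\(S\), as we see
by applying it to an equation \(xpz^k=yqz^l\).  Let
\(\Hils\defeq\ell^2(S)\), with the standard basis
\((\xi_\sigma)_{\sigma\in S}\).  Then
\(s_p\xi_\sigma\defeq\xi_{p\sigma}\) defines isometries with
\(s_ps_q=s_{pq}\).  For letters \(x,y\), we get
\begin{equation}
  \label{eq:covariance}
  s_x^*s_y=
  \begin{cases}
    1&\text{if }x=y,\\
    s_{x\bs y}s_{y\bs x}^*&\text{if }x\sim y,\\
    0&\text{otherwise.}
  \end{cases}
\end{equation}
We abbreviate
\[
  e_p\defeq s_ps_p^*,\qquad m[p]\defeq s_p^*ms_p
  \qquad\text{for } p\in P,\ m\in\Bound(\Hils).
\]
Then \(m[p][q]=m[pq]\) and \(\norm{m[p]}\le\norm{m}\).

\begin{lemma}
  \label{lem:F}
  Let \(F\defeq\{0,1\}\cup\{s_us_v^*\mid u,v\in\Lambda_0\}\).
  \begin{enumerate}
  \item \label{en:F1}%
    \(F\) is closed under products and adjoints, and
    \(s_z^*Fs_z\subseteq\{0,1\}\).
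  \item \label{en:F2}%
    If \(\abs{p}=\abs{q}\), then \(s_p^*Fs_q\subseteq F\).
  \item \label{en:F3}%
    For \(f\in F\) and \(p\in P\), there are \(f'\in F\) and
    \(p'\in P\) with \(\abs{p'}=\abs{p}\) and \(fs_p=s_{p'}f'\).
  \item \label{en:F4}%
    If \(L\subseteq P\) is a finite set of elements of positive
    length, then there is \(\sigma\in S\) with \(s_p^*\xi_\sigma=0\)
    for all \(p\in L\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  The isometries~\(s_u\) for \(u\in\Lambda_0\) have orthogonal ranges
  by \ref{en:independent} and~\eqref{eq:covariance}.  This
  gives~\ref{en:F1}.  It suffices to prove \ref{en:F2} and~\ref{en:F3}
  for letters.  We have \(s_x^*s_y\in F\) for all letters \(x,y\)
  by~\eqref{eq:covariance}.  This settles the case \(f=1\), and
  \(f=0\) is trivial.  If \(f=s_us_v^*\), then
  \(s_x^*fs_y=(s_x^*s_u)(s_v^*s_y)\in F\) and
  \(fs_x=s_u(s_v^*s_x)\in s_uF\).

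  In~\ref{en:F4}, we may assume that~\(L\) consists of letters.
  Choose \(y\in\Lambda\) outside~\(L\).  Then choose \(u\in\Lambda_0\)
  different from the finitely many letters \(y\bs x\) with \(x\in L\),
  \(x\sim y\).  Now \(s_x^*s_ys_u=0\) for all \(x\in L\)
  by~\eqref{eq:covariance}.  So \(\sigma\defeq yuo\) works.
\end{proof}

Call \(s_ps_q^*\) a \emph{monomial of degree} \(\abs{p}-\abs{q}\).  If
\(\abs{q}\le\abs{r}\), then Lemma~\ref{lem:F} gives
\(s_q^*s_r\in s_{r'}F\) for some~\(r'\) of length \(\abs{r}-\abs{q}\).
This and the adjoint statement show that a product of monomials of
degrees \(k\) and~\(l\) is~\(0\) or a monomial of degree \(k+l\).  So
the spaces
\[
  B_k\defeq\clsp{}\{s_ps_q^*\mid \abs{p}-\abs{q}=k\},\qquad k\in\Z,
\]
satisfy \(B_kB_l\subseteq B_{k+l}\) and \(B_k^*=B_{-k}\).  That is,
they form a Fell bundle over~\(\Z\).  Let \(A\defeq B_0\) be its unit
fibre and let \(\Alg\subseteq A\) be the dense \Star{}subalgebra
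spanned by the monomials of degree~\(0\).

Limits over an infinite index set will always refer to the filter of
cofinite subsets.

\begin{proposition}
  \label{pro:A}
  The \(\Cst\)\nb-algebra~\(A\) has the following properties:
  \begin{enumerate}
  \item \label{en:A_AF}%
    each finite subset of~\(\Alg\) lies in a finite-dimensional
    \Star{}subalgebra, so that~\(A\) is a unital AF-algebra;
  \item \label{en:A_corner}%
    \(s_p^*As_p=A\) and \(s_pAs_p^*=e_pAe_p\) for all \(p\in P\);
  \item \label{en:A_irreducible}%
    \(A\) acts irreducibly on~\(\Hils\);
  \item \label{en:A_ideals}%
    for each non-zero ideal~\(J\) in~\(A\), there is \(n\in\N\) such
    that \(e_p\in J\) whenever \(\abs{p}\ge n\);
  \item \label{en:A_character}%
    there is a character~\(\chi\) on~\(A\) with
    \(\chi(a)=\lim_{x\in\Lambda}\chi(a[x])\) for all \(a\in A\).
  \end{enumerate}
\end{proposition}

\begin{proof}
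  Let
  \(\Alg_n\defeq\spn{}\{s_pfs_q^*\mid \abs{p}=\abs{q}=n,\ f\in F\}\).
  Then \(\Alg=\sum_{n\ge0}\Alg_n\) and \(\Alg_n^*=\Alg_n\).
  Lemma~\ref{lem:F} implies \(\Alg_k\Alg_n\subseteq\Alg_n\) for
  \(k\le n\).

  We prove~\ref{en:A_AF}.  A finite subset of~\(\Alg_n\) involves a
  finite set \(L\subseteq P\) of elements of length~\(n\) and finitely
  many elements of~\(F\).  There is a finite \Star{}subsemigroup
  \(F'\subseteq F\) that contains the latter and all \(s_q^*s_p\) with
  \(p,q\in L\).  The elements \(s_pfs_q^*\) with \(p,q\in L\),
  \(f\in F'\) span a finite-dimensional \Star{}algebra.  So the claim
  holds for subsets of~\(\Alg_n\).  We extend it to
  \(\Alg_0+\dotsb+\Alg_n\) by induction.  Let
  \(D\subseteq\Alg_0+\dotsb+\Alg_{n-1}\) be a finite-dimensional
  \Star{}subalgebra with \(1\in D\), and let \(Y\subseteq\Alg_n\) be
  finite.  Then \(DYD\subseteq\Alg_n\) generates a finite-dimensional
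  \Star{}algebra~\(D'\) with \(DD'\subseteq D'\).  So \(D+D'\) is a
  finite-dimensional \Star{}algebra that contains \(D\) and~\(Y\).

  The inclusions \(s_p^*As_p\subseteq A\) and \(s_pAs_p^*\subseteq A\)
  hold because \(s_p\in B_{\abs{p}}\).  Together, they
  imply~\ref{en:A_corner}.

  If \(a\in\Alg_n\), then \(a[z^n]\in\spn F\), and so \(a[z^k]\) is a
  scalar for \(k>n\).  This scalar is \(\braket{\xi_o}{a\xi_o}\)
  because \(s_z\xi_o=\xi_o\).  Hence
  \begin{equation}
    \label{eq:excision}
    \lim_{k\to\infty}{}\norm{a[z^k]-\braket{\xi_o}{a\xi_o}\cdot1}=0
    \qquad\text{for all }a\in A.
  \end{equation}
  The projections~\(e_{z^k}\) decrease to a projection \(e\in A''\)
  with \(e\xi_o=\xi_o\).  Equation~\eqref{eq:excision} gives
  \(eAe=\CC e\) and hence \(eA\xi_o=\CC\xi_o\).  The vector~\(\xi_o\)
  is cyclic for~\(A\) because
  \(s_ps_{z^{\abs{p}}}^*\xi_o=\xi_{po}\).  So~\(A''\) contains the
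  rank-one projection onto a cyclic vector.  This
  proves~\ref{en:A_irreducible}.

  Let \(a\in J\) be positive and non-zero.  There is \(r\in P\) with
  \(\braket{\xi_{ro}}{a\xi_{ro}}>0\).  By~\eqref{eq:excision} for
  \(a[r]\), there is~\(k\) such that \(a[q]\) is invertible for
  \(q\defeq rz^k\).  Then \(e_qae_q\) is invertible in \(e_qAe_q\).
  So \(e_q\in J\).  If \(\abs{p}=\abs{q}\), then \(s_ps_q^*\in A\) and
  so \(e_p\in J\).  Since \(e_{pp'}\le e_p\), this
  proves~\ref{en:A_ideals}.

  The subspace \(\mathcal I\defeq\sum_{n\ge1}\Alg_n\) is an algebraic
  ideal in~\(\Alg\).  It is spanned by the monomials \(s_ps_q^*\) with
  \(\abs{p}=\abs{q}\ge1\).  Each element of~\(\mathcal I\) kills some
  basis vector by Lemma~\ref{lem:F}.\ref{en:F4}.  So the closure
  of~\(\mathcal I\) does not contain~\(1\).  Then it is the kernel of
  a character~\(\chi\).  It suffices to check the formula
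  in~\ref{en:A_character} on monomials.  It is clear for \(a=1\).  Let
  \(a=s_{yp}s_{y'q}^*\) with letters \(y,y'\) and \(\abs{p}=\abs{q}\).
  If \(x\neq y\), then \(s_x^*s_y\in\mathcal I\) and hence
  \(a[x]=(s_x^*s_y)(s_ps_q^*)(s_{y'}^*s_x)\in\mathcal I\).  So
  \(\chi(a[x])=0=\chi(a)\).
\end{proof}

\begin{remark}
  \label{rem:covering}
  Let~\(I_n\) be the ideal generated by the projections~\(e_p\) with
  \(\abs{p}=n\).  It is essential, and each \(e_pAe_p\cong A\) is a
  full corner in it.  So the Hilbert bimodules~\(e_pA\) give dense
  Morita coverings in the sense of \cite[Definition~6.7]{KM}.  A
  single corner suffices for that.  The whole family, with its
  overlaps~\eqref{eq:covariance}, matters for the multipliers
  of~\(I_n\).
\end{remark}

\section{A convenient overlap system}
\label{sec:relations}

We first describe a small example that shows the mechanism.

\begin{example}
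  \label{exa:binary}
  Take letters \(\la_i,\lb_i,\lc_i\) for~\(i\) in an uncountable set,
  with the relations
  \[
    \la_i\lc_j=\lb_j\la_i,\qquad \lb_i\lc_j=\lc_j\la_i.
  \]
  Read \(\la_i\), \(\lb_i\) and~\(\lc_i\) as the digits \(0\),
  \(\frac12\) and~\(1\) in a redundant binary expansion.  The
  relations are the rules for carrying.  So each element of~\(P\) has
  a value in~\([0,2]\), and multiplication by this value will
  implement a derivation of~\(A\).  The indices make the range of
  each~\(s_{\lb_j}\) meet the ranges of all \(s_{\la_i}\)
  and~\(s_{\lc_i}\).
\end{example}

This example would do for everything except the statements about
derivations that become inner at a given stage.  To cover those as
well, we use one family of letters~\(\lc_i\) for each node of a
forest.

A \emph{node} is either the symbol~\(\infty\) or a non-empty, strictly
decreasing, finite sequence of countable ordinals.  The set~\(Q\) of
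nodes has cardinality~\(\aleph_1\).  The \emph{rank} \(\rk(\mu)\) of a
sequence~\(\mu\) is its last entry.  Its \emph{children} arise by
appending one ordinal below \(\rk(\mu)\).  The only child
of~\(\infty\) is~\(\infty\), and \(\rk(\infty)\) is larger than all
ordinals by convention.  Let \(Q'\subseteq Q\) be the set of all
children.  Each \(\nu\in Q'\) is a child of a unique node~\(\nu^-\).
A node has at most countably many children.  So we may choose integers
\(N_\nu\ge2\) for \(\nu\in Q'\) with \(N_\infty=2\) and
\begin{equation}
  \label{eq:N}
  \sum_{\nu^-=\mu}\frac1{N_\nu}\le\frac12
  \qquad\text{for all }\mu\in Q.
\end{equation}

Let~\(\Omega\) be a set of cardinality~\(\aleph_1\) and fix an
injective map \(Q'\times\Omega\to\Omega\),
\((\nu,i)\mapsto\nu*i\).  Let~\(\Lambda_0\) consist of the letters
\(\la_i\) and~\(\lc^\mu_i\) for \(i\in\Omega\), \(\mu\in Q\).
Let~\(\Lambda\) contain, in addition, the letters~\(\lb^{\nu,k}_i\)
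for \(i\in\Omega\), \(\nu\in Q'\), \(0<k<N_\nu\).  We extend this
notation by
\[
  \lb^{\nu,0}_i\defeq\la_i,\qquad
  \lb^{\nu,N_\nu}_i\defeq\lc^{\nu^-}_i.
\]
We impose the relations
\begin{equation}
  \label{eq:relations}
  \lb^{\nu,k}_i\,\lc^\nu_j=\lb^{\nu,k+1}_j\,\la_{\nu*i}
  \qquad\text{for }\nu\in Q',\ 0\le k<N_\nu,\ i,j\in\Omega.
\end{equation}
That is, for \(x=\lb^{\nu,k}_i\) and \(y=\lb^{\nu,k+1}_j\), we declare
\(x\sim y\), \(y\sim x\), \(x\bs y\defeq\lc^\nu_j\) and
\(y\bs x\defeq\la_{\nu*i}\).

\begin{lemma}
  \label{lem:is_overlap}
  This defines an overlap system.
\end{lemma}

\begin{proof}
  Since \(N_\nu\ge2\), at least one of the letters \(x\) and~\(y\)
  above lies outside~\(\Lambda_0\).  This gives~\ref{en:independent}.
  That letter determines~\(\nu\).  For fixed~\(\nu\), the
  letters~\(\lb^{\nu,k}_i\) with \(0\le k\le N_\nu\), \(i\in\Omega\)
  are distinct.  So the set \(\{x,y\}\) determines \(\nu,k,i,j\), and
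  the operation~\(\bs\) is well defined.  Now let \(x\sim y\) be
  arbitrary.  If \(x\bs y=\lc^\nu_j\), then \(x=\lb^{\nu,k}_i\) for
  unique \(k,i\), and \(y=\lb^{\nu,k+1}_j\).  If
  \(x\bs y=\la_{\nu*i}\), then this letter determines \(\nu\)
  and~\(i\); we have \(x=\lb^{\nu,k+1}_j\) for unique \(k,j\), and
  \(y=\lb^{\nu,k}_i\).  So \(x\) and \(x\bs y\) determine~\(y\), which
  is~\ref{en:injective}.
\end{proof}

From here on, \(P\), \(S\), \(\Hils\) and~\(A\) belong to this overlap
system, and~\(z\) is one of the letters~\(\la_i\).  The monoid~\(P\)
has cardinality~\(\aleph_1\), and the projections~\(e_{\la_i}\) are
orthogonal.  So~\(A\) has density character~\(\aleph_1\).

Define an operator~\(T\) on \(\ell^1(Q,\R)\) by
\((T\lambda)(\nu)\defeq\lambda(\nu^-)/N_\nu\) for \(\nu\in Q'\) and
\((T\lambda)(\nu)\defeq0\) otherwise.  Then \(\norm{T}\le\frac12\)
by~\eqref{eq:N}.  For \(\lambda\in\ell^1(Q,\R)\), we give the letters
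the weights
\[
  w_\lambda(\la_i)\defeq0,\qquad
  w_\lambda(\lc^\mu_i)\defeq\lambda(\mu),\qquad
  w_\lambda(\lb^{\nu,k}_i)\defeq\frac{k}{N_\nu}\,\lambda(\nu^-).
\]
The last formula is also correct for \(k=0\) and \(k=N_\nu\).

\begin{lemma}
  \label{lem:h}
  The formula
  \[
    h_\lambda(x_1\dotsm x_n)\defeq
    w_\lambda(x_1)+w_{T\lambda}(x_2)+\dotsb+w_{T^{n-1}\lambda}(x_n)
  \]
  defines a function on~\(P\) that descends to~\(S\).  View it as a
  self-adjoint diagonal operator on~\(\Hils\).  The map
  \(\lambda\mapsto h_\lambda\) is linear,
  \(\norm{h_\lambda}\le2\norm{\lambda}_1\), and
  \begin{equation}
    \label{eq:h_s}
    h_\lambda s_p=s_p\bigl(h_\lambda(p)+h_{T^{\abs{p}}\lambda}\bigr)
    \qquad\text{for all }p\in P.
  \end{equation}
  Furthermore, \([h_\lambda,A]\subseteq A\).
\end{lemma}

\begin{proof}
  Both sides of~\eqref{eq:relations} have the value
  \((k+1)\lambda(\nu^-)/N_\nu\).  The same holds with
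  \(T^{n-1}\lambda\) instead of~\(\lambda\).  So the value of a word
  does not change if a relation is applied in the positions
  \(n,n+1\).  Thus~\(h_\lambda\) is defined on~\(P\).  It descends
  to~\(S\) because~\(z\) has weight~\(0\).  The norm estimate follows
  from \(\abs{w_\lambda(x)}\le\norm{\lambda}_1\) and
  \(\norm{T}\le\frac12\).  Equation~\eqref{eq:h_s} restates
  \(h_\lambda(pq)=h_\lambda(p)+h_{T^{\abs{p}}\lambda}(q)\).  Together
  with its adjoint, it gives
  \([h_\lambda,s_ps_q^*]=(h_\lambda(p)-h_\lambda(q))s_ps_q^*\) if
  \(\abs{p}=\abs{q}\).
\end{proof}

Let \(1_\mu\in\ell^1(Q,\R)\) be the characteristic function of a
node~\(\mu\).  We write~\(h_\mu\) for~\(h_{1_\mu}\) and define the
derivations
\[
  \delta_\mu\defeq\ad(h_\mu)|_A.
\]
So \(\ima\delta_\mu\) is a \Star{}derivation.  We abbreviate
\(h\defeq h_\infty\) and \(\delta\defeq\delta_\infty\).  Since
\(T1_\infty=\frac12\cdot1_\infty\), we have
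\begin{equation}
  \label{eq:self_similar}
  0\le h\le2,\qquad
  hs_p=s_p\bigl(h(p)+2^{-\abs{p}}h\bigr).
\end{equation}

\section{Limits along Morita coverings}
\label{sec:limits}

Proposition~\ref{pro:A}.\ref{en:A_character} says that an element
of~\(A\) has almost the same value under~\(\chi\) on most of the
corners \(e_xAe_x\).  We are going to show that local multipliers
inherit a part of this property.  The reason is the following
classical fact about double limits, which fails for countable sets.

\begin{lemma}
  \label{lem:plank}
  Let \(g\colon\Omega\times\Omega\to\CC\).  Assume that
  \(g_1(i)\defeq\lim_j g(i,j)\) exists for all~\(i\) and that
  \(g_2(j)\defeq\lim_i g(i,j)\) exists for all~\(j\).  Then
  \(\lim_i g_1(i)\) and \(\lim_j g_2(j)\) exist and are equal.
\end{lemma}

\begin{proof}
  A convergent function on~\(\Omega\) is equal to its limit outside a
  countable set.  Let \((i_n)_{n\in\N}\) be a sequence of distinct
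  elements of~\(\Omega\).  For all~\(j\) outside a countable set, we
  have \(g(i_n,j)=g_1(i_n)\) for all~\(n\), and hence
  \(g_1(i_n)\to g_2(j)\).  Since~\(\Omega\) is uncountable, there is a
  unique \(t\in\CC\) such that \(g_2=t\) outside a countable set, and
  \(g_1(i_n)\to t\).  This holds for any sequence of distinct
  elements.  So \(\lim_i g_1(i)=t\).  By symmetry, \(g_2\) converges
  as well.  Its limit must be~\(t\).
\end{proof}

\begin{definition}
  \label{def:admissible}
  An \emph{admissible pair} consists of a linear subspace~\(V\) with
  \(A\subseteq V\subseteq\Bound(\Hils)\) and a linear functional of
  norm~\(1\) on~\(V\) that extends~\(\chi\), again denoted
  by~\(\chi\), such that \(m[x]\in V\) and
  \begin{equation}
    \label{eq:admissible}
    \chi(m)=\lim_i\chi(m[\la_i])=\lim_i\chi(m[\lc^\infty_i])
  \end{equation}
  for all \(m\in V\), \(x\in\Lambda\).
\end{definition}

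\begin{lemma}
  \label{lem:propagate}
  Let \((V,\chi)\) be admissible, \(\nu\in Q'\) and
  \(m\in\Bound(\Hils)\).  Assume that \(m[x]\in V\) and
  \(\chi(m[x])=\lim_j\chi(m[x\lc^\nu_j])\) for all \(x\in\Lambda\).
  Then the limits
  \[
    \lim_i\chi(m[\la_i])\qquad\text{and}\qquad
    \lim_i\chi(m[\lc^{\nu^-}_i])
  \]
  exist and are equal.
\end{lemma}

\begin{proof}
  Let \(0\le k<N_\nu\).  By~\eqref{eq:relations}, we may define
  \[
    g(i,j)\defeq\chi(m[\lb^{\nu,k}_i\lc^\nu_j])
    =\chi(m[\lb^{\nu,k+1}_j\la_{\nu*i}]).
  \]
  The assumption gives \(\lim_j g(i,j)=\chi(m[\lb^{\nu,k}_i])\).
  Since \(i\mapsto\nu*i\) is injective, \eqref{eq:admissible} for
  \(m[\lb^{\nu,k+1}_j]\in V\) gives
  \(\lim_i g(i,j)=\chi(m[\lb^{\nu,k+1}_j])\).  By
  Lemma~\ref{lem:plank}, the limits
  \(\lim_i\chi(m[\lb^{\nu,k}_i])\) and
  \(\lim_j\chi(m[\lb^{\nu,k+1}_j])\) exist and are equal.  Now
  let~\(k\) run from~\(0\) to \(N_\nu-1\).
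\end{proof}

\begin{proposition}
  \label{pro:saturated}
  There is an admissible pair \((V,\chi)\) such that~\(V\) is norm
  closed and contains each \(m\in\Bound(\Hils)\) with \(m[x]\in V\)
  for all \(x\in\Lambda\).
\end{proposition}

\begin{proof}
  The pair \((A,\chi)\) is admissible by Proposition~\ref{pro:A}.
  Order the admissible pairs by extension.  The union of a non-empty
  chain is admissible.  So Zorn's Lemma gives a maximal pair
  \((V,\chi)\).  The functionals \(m\mapsto\chi(m[x])\) are
  contractive.  Hence~\eqref{eq:admissible} extends to the closure
  of~\(V\), and~\(V\) is closed by maximality.

  Let~\(V'\) be the space of all \(m\in\Bound(\Hils)\) with
  \(m[x]\in V\) for all~\(x\).  It contains~\(V\).
  Lemma~\ref{lem:propagate} with \(\nu=\nu^-=\infty\) applies to each
  \(m\in V'\).  So we may define
  \[
    \chi'(m)\defeq\lim_i\chi(m[\la_i])=\lim_i\chi(m[\lc^\infty_i]).
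  \]
  This is a contractive linear functional on~\(V'\), and it
  extends~\(\chi\) by~\eqref{eq:admissible}.  Thus \((V',\chi')\) is
  admissible, and \(V'=V\).
\end{proof}

We fix such a pair.  For a node~\(\mu\), let
\[
  V_\mu\defeq\Bigl\{m\in V\Bigm|
  \chi(m[p])=\lim_i\chi(m[p\lc^\mu_i])\text{ for all }p\in P\Bigr\}.
\]
This is a closed subspace that is invariant under the maps
\(m\mapsto m[q]\) for \(q\in P\).  It contains~\(A\) by
Proposition~\ref{pro:A}, and \(V_\infty=V\).

\begin{lemma}
  \label{lem:parent}
  Let \(\nu\in Q'\) and \(m\in\Bound(\Hils)\).  If \(m[x]\in V_\nu\)
  for all \(x\in\Lambda\), then \(m\in V_{\nu^-}\).
\end{lemma}

\begin{proof}
  Proposition~\ref{pro:saturated} gives \(m\in V\).  Let \(p\in P\).
  Then \(m[px]\in V_\nu\) for all \(x\in\Lambda\) because~\(px\) has
  positive length.  So Lemma~\ref{lem:propagate} applies to~\(m[p]\).
  Together with~\eqref{eq:admissible}, it gives
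  \(\lim_i\chi(m[p\lc^{\nu^-}_i])=\lim_i\chi(m[p\la_i])=\chi(m[p])\).
\end{proof}

We write~\(\omega\gamma\) for the product of ordinals, so that
\(\omega(\gamma+1)=\omega\gamma+\omega\).

\begin{proposition}
  \label{pro:contained}
  If \(\rk(\mu)\ge\omega\gamma\), then
  \(A^{(\gamma)}\subseteq V_\mu\).  In particular,
  \(A^{(\gamma)}\subseteq V\) for all ordinals~\(\gamma\).
\end{proposition}

\begin{proof}
  We use induction on~\(\gamma\), for all nodes at once.  The case
  \(\gamma=0\) and the limit step hold because~\(V_\mu\) is closed and
  contains~\(A\).  Assume the claim for~\(\gamma\) and let
  \(\rk(\mu)\ge\omega\gamma+\omega\).  It suffices to prove
  \(m\in V_\mu\) if \(m\in\Mult(J)\) for a non-zero ideal~\(J\)
  in~\(A^{(\gamma)}\).

  By Lemma~\ref{lem:tower}.\ref{en:tower_detect} and
  Proposition~\ref{pro:A}.\ref{en:A_ideals}, there is \(n\ge1\) such
  that \(e_p\in J\) whenever \(\abs{p}=n\).  Choose nodes
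  \(\mu_0=\mu,\mu_1,\dotsc,\mu_n\), each a child of the previous one,
  with \(\rk(\mu_n)\ge\omega\gamma\).  If \(\mu=\infty\), we take
  \(\mu_k=\infty\).  Otherwise, we append the ordinals
  \(\omega\gamma+(n-1),\dotsc,\omega\gamma+1,\omega\gamma\)
  to~\(\mu\), one at a time.  If \(\abs{p}=n\), then
  \[
    me_p\in J\subseteq A^{(\gamma)}\subseteq V_{\mu_n}.
  \]
  Hence \(m[p]=(me_p)[p]\in V_{\mu_n}\).  Lemma~\ref{lem:parent} now
  gives \(m[p]\in V_{\mu_{n-1}}\) whenever \(\abs{p}=n-1\).  After
  \(n\)~such steps, we arrive at \(m\in V_{\mu_0}=V_\mu\).
\end{proof}

The last lemma of this section says that an element of~\(V\) cannot
tell the points in the spectrum of~\(h\) apart.

\begin{lemma}
  \label{lem:states}
  Let \(m\in V\), \(r\in[0,2]\) and \(t\in\R\).  Then
  \[
    r-\chi(m)\in\Num(h-m),\qquad
    \eul^{\ima tr}\chi(m)\in\Num(m\eul^{\ima th}).
  \]
\end{lemma}

\begin{proof}
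  Write \(r=\sum_{n\ge1}2^{1-n}d_n\) with \(d_n\in\{0,1\}\).  We
  choose letters~\(x_n\) recursively, of the form~\(\la_i\) if
  \(d_n=0\) and~\(\lc^\infty_i\) if \(d_n=1\), such that
  \(p_n\defeq x_1\dotsm x_n\) satisfies \(\chi(m[p_n])=\chi(m)\).
  This is possible because the limits in~\eqref{eq:admissible} are
  attained outside a countable set.  Then \(h(p_n)\to r\).  So
  \(\norm{(h-r)s_{p_n}}\to0\) by~\eqref{eq:self_similar}, and hence
  \(\norm{(\eul^{\ima th}-\eul^{\ima tr})s_{p_n}}\to0\).

  Since \(\norm{\chi}=\chi(1)=1\), the Hahn--Banach Theorem
  extends~\(\chi\) to a state~\(\varphi\) on~\(\Bound(\Hils)\).  The
  states \(\varphi_n(y)\defeq\varphi(y[p_n])\) satisfy
  \(\varphi_n(m)=\chi(m)\).  Therefore,
  \(\varphi_n(h-m)\to r-\chi(m)\) and
  \(\varphi_n(m\eul^{\ima th})\to\eul^{\ima tr}\chi(m)\).
\end{proof}

\section{The main results for derivations}
\label{sec:main}

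We can now say exactly when each of our derivations becomes inner.

\begin{theorem}
  \label{the:exact_stage}
  Let~\(\mu\) be a node and~\(\gamma\) an ordinal.  The following are
  equivalent:
  \begin{enumerate}[wide,label=\textup{(\ref*{the:exact_stage}.\arabic*)}]
  \item \label{en:stage_inner}%
    \(\delta_\mu\) is inner in~\(A^{(\gamma)}\);
  \item \label{en:stage_member}%
    \(h_\mu\in A^{(\gamma)}\);
  \item \label{en:stage_rank}%
    \(\rk(\mu)<\omega\gamma\).
  \end{enumerate}
\end{theorem}

\begin{proof}
  Lemma~\ref{lem:one_corner}.\ref{en:inner_iff} shows that
  \ref{en:stage_inner} and~\ref{en:stage_member} are equivalent.
  Equation~\eqref{eq:h_s} gives
  \[
    h_\mu[\lc^\mu_i]=1+h_{T1_\mu}=1+h_\mu[\la_i]
    \qquad\text{for all }i\in\Omega.
  \]
  If \(h_\mu\in V_\mu\), then applying~\(\chi\) and taking limits
  yields \(\chi(h_\mu)=1+\chi(h_\mu)\).  So \(h_\mu\notin V_\mu\).
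  Thus~\ref{en:stage_member} implies~\ref{en:stage_rank} by
  Proposition~\ref{pro:contained}.

  We prove the converse by induction on~\(\gamma\).  There is nothing
  to prove for \(\gamma=0\).  If~\(\gamma\) is a limit ordinal, then
  \(\rk(\mu)<\omega\eta\) for some \(\eta<\gamma\), and we are done.
  Assume the claim for~\(\gamma\) and let
  \(\rk(\mu)<\omega(\gamma+1)\).  Then \(\rk(\mu)<\omega\gamma+n\) for
  some \(n\in\N\).  The function \(\lambda\defeq T^n1_\mu\) is
  supported on the descendants of~\(\mu\) in the \(n\)th generation.
  These have rank below~\(\omega\gamma\).  By Lemma~\ref{lem:h}, the
  series \(h_\lambda=\sum_\nu\lambda(\nu)h_\nu\) converges in norm.
  So \(h_\lambda\in A^{(\gamma)}\) by the induction hypothesis.

  Pick \(p\in P\) with \(\abs{p}=n\).  The unitary
  \(s_p\colon\Hils\to e_p\Hils\) carries~\(A\) onto \(e_pAe_p\).
  Hence it carries~\(A^{(\gamma)}\) onto \((e_pAe_p)^{(\gamma)}\).
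  The latter is contained in~\(A^{(\gamma)}\) by
  Lemma~\ref{lem:tower}.\ref{en:tower_corner}.  Thus
  \[
    h_\mu e_p=s_p(h_\mu(p)+h_\lambda)s_p^*\in A^{(\gamma)}.
  \]
  Then \(h_\mu\in A^{(\gamma+1)}\) by
  Lemma~\ref{lem:one_corner}.\ref{en:one_corner}.
\end{proof}

\begin{theorem}
  \label{the:never_inner}
  There are a unital, primitive AF-algebra~\(A\) of density
  character~\(\aleph_1\) and a derivation~\(\delta\) of~\(A\) such
  that
  \[
    \norm{\delta-\ad(m)|_A}\ge\norm{\delta}=2
  \]
  for all ordinals~\(\gamma\) and all \(m\in A^{(\gamma)}\).  In
  particular, \(\delta\) is not inner in \(\Mloc(A)\).
\end{theorem}

\begin{proof}
  We take \(A\) and \(\delta=\ad(h)|_A\) as above.
  Stampfli~\cite{Stampfli} proved that \(\ad(y)\) has norm
  \(2\inf_{t\in\CC}\norm{y-t}\) on~\(\Bound(\Hils)\) for each
  \(y\in\Bound(\Hils)\).  By the Kaplansky Density Theorem, its
  restriction to the irreducible algebra~\(A\) has the same norm.
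  Since \(\norm{h-1}\le1\), we get \(\norm{\delta}\le2\).  Let
  \(m\in A^{(\gamma)}\) and \(t\in\CC\).  Then \(m+t\in V\) by
  Proposition~\ref{pro:contained}.  By Lemma~\ref{lem:states} with
  \(r=0\) and \(r=2\), the set \(\Num(h-m-t)\) contains two points at
  distance~\(2\).  So \(\norm{h-m-t}\ge1\).  Thus
  \(\norm{\delta-\ad(m)|_A}\ge2\).  The case \(m=0\) gives
  \(\norm{\delta}=2\).
\end{proof}

\begin{corollary}
  \label{cor:closed_outer}
  Each~\(A^{(\gamma)}\) has an outer derivation.  There is a unital,
  primitive \(\Cst\)\nb-algebra~\(D\) with \(\Mloc(D)=D\) that has an
  outer derivation.
\end{corollary}

\begin{proof}
  The map \(\ad(h)\) restricts to a derivation of~\(A^{(\gamma)}\) by
  Lemma~\ref{lem:tower}.\ref{en:tower_derivation}.  It is outer by
  Theorem~\ref{the:never_inner}.  The algebras~\(A^{(\gamma)}\) form an
  increasing family of subsets of~\(\Bound(\Hils)\), indexed by all
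  ordinals.  So \(A^{(\gamma+1)}=A^{(\gamma)}\) for some~\(\gamma\).
  Take \(D\defeq A^{(\gamma)}\).
\end{proof}

\begin{theorem}
  \label{the:tower}
  Let~\(A\) be as above.  For each countable ordinal~\(\gamma\), there
  is a derivation of~\(A\) that is inner in~\(A^{(\gamma+1)}\) and not
  in~\(A^{(\gamma)}\).  Hence the algebras~\(A^{(\gamma)}\) for
  \(\gamma\le\omega_1\) are all different.  In particular,
  \[
    A\subsetneq\Mloc(A)\subsetneq\Mloc(\Mloc(A))\subsetneq
    \Mloc(\Mloc(\Mloc(A)))\subsetneq\dotsb.
  \]
\end{theorem}

\begin{proof}
  The ordinal~\(\omega\gamma\) is countable.  Apply
  Theorem~\ref{the:exact_stage} to the sequence~\(\mu\) whose only
  entry is~\(\omega\gamma\).
\end{proof}

\begin{remark}
  \label{rem:not_Morita}
  Being inner in the local multiplier algebra is not a Morita
  invariant property of derivations.  Indeed, let \(\rk(\mu)=\omega\)
  and \(x\in\Lambda\).  The proof of Theorem~\ref{the:exact_stage}
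  shows \(h_\mu e_x\in\Mloc(e_xAe_x)\).  So the restriction
  of~\(\delta_\mu\) to \(e_xAe_x\) is implemented by a local
  multiplier.  This algebra is a full corner in the ideal~\(I_1\) of
  Remark~\ref{rem:covering}.  The restriction of~\(\delta_\mu\)
  to~\(I_1\) is not implemented by a local multiplier
  because~\(I_1\) is irreducible and
  \(h_\mu\notin\Mloc(A)=\Mloc(I_1)\).
\end{remark}

\section{Application of Morita globalisations to properly outer actions}
\label{sec:outer}

The \Star{}derivation~\(\ima\delta\) generates the norm continuous
flow
\[
  \alpha_t\defeq\exp(\ima t\delta)=\Ad(\eul^{\ima th})|_A,\qquad
  t\in\R.
\]
By~\eqref{eq:self_similar}, it restricts to a slower copy of itself on
each corner:
\begin{equation}
  \label{eq:flow_corner}
  \alpha_t(s_pas_p^*)=s_p\,\alpha_{2^{-\abs{p}}t}(a)\,s_p^*
  \qquad\text{for }a\in A,\ p\in P.
\end{equation}

\begin{theorem}
  \label{the:properly_outer}
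  Let \(t\in\R\).
  \begin{enumerate}
  \item \label{en:outer1}%
    \(\alpha_t\) is properly outer if and only if \(\abs{t}\ge\pi/2\).
  \item \label{en:outer2}%
    \(\alpha_t\) does not satisfy Kishimoto's condition.
  \item \label{en:outer3}%
    The \(\Z\)\nb-action generated by~\(\alpha_{\pi/2}\) is pointwise
    properly outer, and~\(A\) does not detect ideals in its crossed
    product.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Let \(\abs{t}\ge\pi/2\) and \(m\in\Mloc(A)\subseteq V\).
  Lemma~\ref{lem:states} with \(r=0\) and \(r=\pi/\abs{t}\) shows that
  the convex set \(\Num(m\eul^{\ima th})\) contains~\(\pm\chi(m)\).
  Hence
  \begin{equation}
    \label{eq:zero_in_Num}
    0\in\Num(m\eul^{\ima th})\qquad
    \text{for all }m\in\Mloc(A),\ \abs{t}\ge\pi/2.
  \end{equation}
  So~\(\alpha_t\) is properly outer by Lemma~\ref{lem:numerical}.  Now
  let \(\abs{t}<\pi/2\).  The spectrum of~\(\eul^{\ima th}\) lies on
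  an arc of length~\(2\abs{t}\), and hence in a disc of radius
  \(\sin\abs{t}\).  Since
  \(\norm{\alpha_t(a)-a}=\norm{[\eul^{\ima th},a]}\), we get
  \(\norm{\alpha_t-\id}\le2\sin\abs{t}<2\).  This
  proves~\ref{en:outer1}.

  Let~\(t\) be arbitrary.  By the last estimate
  and~\eqref{eq:flow_corner}, there is \(p\in P\) such that
  \(\alpha_t-\id\) has norm at most~\(\frac12\) on the hereditary
  subalgebra \(D\defeq e_pAe_p\).  Then
  \(\norm{a\alpha_t(a)}\ge\frac12\) for all \(a\in D^+\) of
  norm~\(1\).  This proves~\ref{en:outer2}.

  The first claim in~\ref{en:outer3} follows from~\ref{en:outer1}.
  The inclusion \(A\subseteq\Bound(\Hils)\) extends to a
  representation of \(A\rtimes\Z\) that maps the canonical unitary
  to~\(\eul^{\ima\pi h/2}\).  The canonical unitary has
  spectrum~\(\TT\), whereas the spectrum of its image lies in a half
  circle.  So the kernel of this representation is a non-zero ideal.
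  It meets~\(A\) trivially.
\end{proof}

\begin{corollary}
  \label{cor:outer_not_Morita}
  There is a properly outer automorphism whose restriction to an
  invariant, full corner is not properly outer.
\end{corollary}

\begin{proof}
  The restriction of~\(\alpha_{\pi/2}\) to the ideal~\(I_1\) is
  properly outer.  By~\eqref{eq:flow_corner}, its restriction to the
  full corner \(e_xAe_x\) for \(x\in\Lambda\) is conjugate
  to~\(\alpha_{\pi/4}\).
\end{proof}

Thus no Morita invariant property of Hilbert bimodules can specialise
to proper outerness for all automorphisms.  This explains why proper
outerness is missing from the permanence results in
\cite[Proposition~6.8]{KM}.

The action in Theorem~\ref{the:properly_outer} is not minimal because
it preserves~\(\ker\chi\).  To get a minimal action, we pass to the
Morita globalisation of the Fell bundle \((B_k)_{k\in\Z}\), see
\cite{Abadie, Quigg} and \cite[Section~7]{KM}.  We only need its
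concrete form.  Let \((\varepsilon_k)_{k\in\Z}\) be the standard basis
of \(\ell^2(\Z)\) and let~\(E_{k,l}\) be the corresponding matrix
units.  Put
\[
  C\defeq\clsp{}\{b\otimes E_{k,l}\mid k,l\in\Z,\ b\in B_{k-l}\}
  \subseteq\Bound(\Hils\otimes\ell^2(\Z)).
\]
This is a \(\Cst\)\nb-algebra.  Define unitaries
\[
  W\defeq\sum_{k\in\Z}1\otimes E_{k-1,k},\qquad
  U_t\defeq\sum_{k\in\Z}\eul^{\ima2^kth}\otimes E_{k,k}
  \quad\text{for }t\in\R.
\]
Clearly, \(WCW^*=C\).  If \(\abs{p}-\abs{q}=k-l\),
then~\eqref{eq:self_similar} gives
\[
  U_t(s_ps_q^*\otimes E_{k,l})U_t^*
  =\eul^{\ima t(2^kh(p)-2^lh(q))}\,s_ps_q^*\otimes E_{k,l}.
\]
So \(U_tCU_t^*=C\) as well.  Let \(G\defeq\Z[1/2]\rtimes\Z\), where
the generator of~\(\Z\) acts by multiplication with~\(2\).  Since
\(WU_tW^*=U_{2t}\), the map \((t,n)\mapsto U_tW^n\) is a unitary
representation of~\(G\).  Conjugation with it defines an action
\(\beta\colon G\to\Aut(C)\).  The group~\(G\) is solvable, so that its
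full and reduced crossed products coincide.

\begin{theorem}
  \label{the:not_simple}
  The \(\Cst\)\nb-algebra~\(C\) is a primitive AF-algebra.  The
  action~\(\beta\) is minimal and pointwise properly outer, and
  \(C\rtimes_\beta G\) is not simple.
\end{theorem}

\begin{proof}
  An operator that commutes with all \(A\otimes E_{k,k}\) is diagonal
  with scalar entries.  If it also commutes with all
  \(s_z\otimes E_{k+1,k}\), then these entries are equal.  So~\(C\) is
  irreducible.  Fix \(N\in\N\).  The elements
  \(s_ps_q^*\otimes E_{k,l}\) with \(\abs{p}-\abs{q}=k-l\) and
  \(\abs{k},\abs{l}\le N\) span a \Star{}algebra.  Conjugation with
  \(\sum_{\abs{k}\le N}s_z^{N-k}\otimes E_{k,k}\) embeds it into the
  matrix algebra \(M_{2N+1}(\Alg)\).  These \Star{}algebras increase
  with~\(N\), and their union is dense in~\(C\).  So~\(C\) is an
  AF-algebra by Proposition~\ref{pro:A}.\ref{en:A_AF}.

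  Let~\(J\) be a non-zero ideal in~\(C\).  Then
  \(J_k\defeq\{a\in A\mid a\otimes E_{k,k}\in J\}\) is an ideal
  in~\(A\).  It is non-zero because~\(J\) is irreducible.  Hence
  \(e_p\in J_0\) for all sufficiently long~\(p\).  The partial
  isometry \(s_p\otimes E_{0,-\abs{p}}\in C\) has the range projection
  \(e_p\otimes E_{0,0}\).  So \(1\otimes E_{k,k}\in J\) for all
  sufficiently negative~\(k\).  The automorphism~\(\beta_{(t,n)}\)
  maps \(1\otimes E_{k,k}\) to \(1\otimes E_{k-n,k-n}\).  Therefore,
  if \(\beta_{(t,n)}(J)=J\) for some \((t,n)\) with \(n\neq0\), then
  \(J=C\).  In particular, \(\beta\) is minimal.

  Next we check the hypothesis of Lemma~\ref{lem:numerical} for
  \(v\defeq U_tW^n\) with \((t,n)\neq(0,0)\).  Let~\(J\) be a non-zero
  ideal with \(vJv^*=J\).  Let \(m\in\Mult(J)\) have the matrix
  entries \(m_{k,l}\in\Bound(\Hils)\).  First assume \(n=0\).
  Choose~\(k\) with \(2^k\abs{t}\ge\pi/2\).  The compression of~\(mv\)
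  to \(\Hils\otimes\varepsilon_k\) is \(m_{k,k}\eul^{\ima2^kth}\), and
  \(m_{k,k}\in\Mult(J_k)\subseteq\Mloc(A)\).  So \(0\in\Num(mv)\)
  by~\eqref{eq:zero_in_Num}.  Now assume \(n\neq0\).  Then \(J=C\) and
  hence \(m_{0,-n}\in B_n\).  Each~\(\xi_\sigma\) is an eigenvector
  of~\(h\).  Thus
  \[
    \abs{\braket{\xi_\sigma\otimes\varepsilon_0}%
      {mv(\xi_\sigma\otimes\varepsilon_0)}}
    =\abs{\braket{\xi_\sigma}{m_{0,-n}\xi_\sigma}}
    \qquad\text{for all }\sigma\in S.
  \]
  Approximate~\(m_{0,-n}\) by a linear combination~\(b\) of monomials
  \(s_ps_q^*\) of degree~\(n\).  In each of them, \(p\) or~\(q\) has
  positive length.  So Lemma~\ref{lem:F}.\ref{en:F4}
  provides~\(\sigma\) with \(\braket{\xi_\sigma}{b\xi_\sigma}=0\).
  Since \(\Num(mv)\) is closed, it contains~\(0\) in this case as
  well.  Hence~\(\beta\) is pointwise properly outer.

  The inclusion of~\(C\) and the unitaries~\(U_tW^n\) form a covariant
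  representation.  Let~\(\varrho\) be the resulting non-zero
  representation of \(C\rtimes_\beta G\).  Let~\(u\) be the unitary
  multiplier of \(C\rtimes_\beta G\) that belongs to \((1,0)\in G\).
  It commutes with \(e\defeq1\otimes E_{0,0}\).  So~\(eu\) is a unitary
  in the corner \(e(C\rtimes_\beta G)e\).  The canonical conditional
  expectation onto~\(C\) kills \(eu^j\) for all \(j\neq0\).  Hence the
  Haar measure is a spectral distribution of~\(eu\), and~\(eu\) has
  spectrum~\(\TT\) in this corner.  Its image
  \(\varrho(eu)\) acts on \(\Hils\otimes\varepsilon_0\)
  as~\(\eul^{\ima h}\), whose spectrum lies on an arc of length~\(2\).
  So~\(\varrho\) is not injective, and \(C\rtimes_\beta G\) is not
  simple.
\end{proof}

Thus each of the three assertions in Theorem~\ref{the:OP} fails
without separability, even for AF-algebras.

\begin{thebibliography}{99}

\bibitem{Abadie}
  F.~Abadie, \emph{Enveloping actions and Takai duality for partial
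    actions}, J. Funct. Anal. \textbf{197} (2003), 14--67.

\bibitem{Ara-Mathieu:Book}
  P.~Ara and M.~Mathieu, \emph{Local multipliers of
    \(\Cst\)\nb-algebras}, Springer Monographs in Mathematics,
  Springer, London, 2003.

\bibitem{Ara-Mathieu:Not_simple}
  P.~Ara and M.~Mathieu, \emph{A not so simple local multiplier
    algebra}, J. Funct. Anal. \textbf{237} (2006), 721--737.

\bibitem{Ara-Mathieu:Second}
  P.~Ara and M.~Mathieu, \emph{When is the second local multiplier
    algebra of a \(\Cst\)\nb-algebra equal to the first?}, Bull. Lond.
  Math. Soc. \textbf{43} (2011), 1167--1180.

\bibitem{AFM}
  M.~Argerami, D.~Farenick and P.~Massey, \emph{The gap between local
    multiplier algebras of \(\Cst\)\nb-algebras}, Q. J. Math.
  \textbf{60} (2009), 273--281.

\bibitem{Dehornoy}
  P.~Dehornoy, \emph{Complete positive group presentations},
  J. Algebra \textbf{268} (2003), 156--197.

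\bibitem{Elliott:Multipliers}
  G.~A. Elliott, \emph{Automorphisms determined by multipliers on
    ideals of a \(\Cst\)\nb-algebra}, J. Funct. Anal. \textbf{23}
  (1976), 1--10.

\bibitem{Elliott:Simple}
  G.~A. Elliott, \emph{Some simple \(\Cst\)\nb-algebras constructed as
    crossed products with discrete outer automorphism groups}, Publ.
  Res. Inst. Math. Sci. \textbf{16} (1980), 299--311.

\bibitem{Frank-Paulsen}
  M.~Frank and V.~I. Paulsen, \emph{Injective envelopes of
    \(\Cst\)\nb-algebras as operator modules}, Pacific J. Math.
  \textbf{212} (2003), 57--69.

\bibitem{Ghasemi-Koszmider}
  S.~Ghasemi and P.~Koszmider, \emph{An extension of compact operators
    by compact operators with no nontrivial multiplier projections},
  J. Noncommut. Geom. \textbf{12} (2018), 1503--1529.

\bibitem{Gogic}
  I.~Gogi\'c, \emph{Derivations of subhomogeneous
    \(\Cst\)\nb-algebras are implemented by local multipliers}, Proc.
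  Amer. Math. Soc. \textbf{141} (2013), 3925--3928.

\bibitem{HOS}
  M.~Hamana, T.~Okayasu and K.~Sait\^o, \emph{Extensions of
    derivations and automorphisms from \(\Cst\)\nb-algebras to their
    injective envelopes}, T\^ohoku Math. J. \textbf{34} (1982),
  277--287.

\bibitem{Kishimoto}
  A.~Kishimoto, \emph{Outer automorphisms and reduced crossed products
    of simple \(\Cst\)\nb-algebras}, Comm. Math. Phys. \textbf{81}
  (1981), 429--435.

\bibitem{KM}
  B.~K. Kwa\'sniewski and R.~Meyer, \emph{Aperiodicity, topological
    freeness and pure outerness: from group actions to Fell bundles},
  Studia Math. \textbf{241} (2018), 257--303.

\bibitem{KM:Extension}
  B.~K. Kwa\'sniewski and R.~Meyer, \emph{Aperiodicity: the almost
    extension property and uniqueness of pseudo-expectations}, Int.
  Math. Res. Not. IMRN (2022), arXiv:2007.05409.

\bibitem{Nica}
  A.~Nica, \emph{\(\Cst\)\nb-algebras generated by isometries and
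    Wiener--Hopf operators}, J. Operator Theory \textbf{27} (1992),
  17--52.

\bibitem{Olesen-Pedersen}
  D.~Olesen and G.~K. Pedersen, \emph{Applications of the Connes
    spectrum to \(\Cst\)\nb-dynamical systems, III}, J. Funct. Anal.
  \textbf{45} (1982), 357--390.

\bibitem{Pedersen}
  G.~K. Pedersen, \emph{Approximating derivations on ideals of
    \(\Cst\)\nb-algebras}, Invent. Math. \textbf{45} (1978), 299--305.

\bibitem{Quigg}
  J.~C. Quigg, \emph{Discrete \(\Cst\)\nb-coactions and
    \(\Cst\)\nb-algebraic bundles}, J. Austral. Math. Soc. Ser.~A
  \textbf{60} (1996), 204--221.

\bibitem{Sakai}
  S.~Sakai, \emph{Derivations of simple \(\Cst\)\nb-algebras, II},
  Bull. Soc. Math. France \textbf{99} (1971), 259--263.

\bibitem{Somerset}
  D.~W.~B. Somerset, \emph{The local multiplier algebra of a
    \(\Cst\)\nb-algebra, II}, J. Funct. Anal. \textbf{171} (2000),
  308--330.

\bibitem{Stampfli}
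  J.~G. Stampfli, \emph{The norm of a derivation}, Pacific J. Math.
  \textbf{33} (1970), 737--747.

\bibitem{Steen-Seebach}
  L.~A. Steen and J.~A. Seebach, Jr., \emph{Counterexamples in
    topology}, 2nd ed., Springer, New York, 1978.

\end{thebibliography}

\end{document}
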